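\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[bookmarks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Obar}{\overline{\mathcal{O}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
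\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title{Central Values of Artin--Schreier $L$-Functions: Non-Vanishing over a Fixed Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $L$-functions of the characters of order $p$ of $\F_q(x)$, where $q$ is a fixed power of the odd prime $p$. We prove that $L(\frac12,\chi)\neq0$ for all but a proportion $O(n^{-1/60})$ of the characters whose conductor has degree $n$. This is the density-one form of Chowla's conjecture for Artin--Schreier characters. We obtain a power saving at every point $s$ for which $q^{s-1/2}$ is a root of unity. Consequently, a given supersingular abelian variety shares no isogeny factor with the Jacobian of almost any curve $y^p-y=f(x)$. The proof follows the Dwork operator as one coefficient of $f$ varies at a double pole of large degree.
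\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

An $L$-function is not expected to vanish at its central point without a reason. For real Dirichlet characters this is a conjecture of Chowla \cite{Chowla}. Over a function field the literal analogue is false, as Li showed \cite{Li}. The philosophy of Katz and Sarnak \cite{KS} predicts a statistical version: in a natural family with no forced zero, the central value should be non-zero for $100\%$ of the members. The difficult case is the one closest to number fields, in which the constant field $\F_q$ is fixed and the conductor grows.

For quadratic characters in odd characteristic this prediction is now a theorem. Bui and Florea \cite{BF} obtained a proportion above $94\%$, and Ellenberg, Li and Shusterman \cite{ELS} obtained proportions that approach $1$ as the constant field grows. Koymans, Pagano and Shusterman \cite{KPS} then reached density one for imaginary quadratic characters when $q\equiv1\pmod 8$. Shen \cite{Shen} extended this to every global function field of odd characteristic. Both proofs build on the $2$-adic method of Smith \cite{Smith}. For tame characters of higher order, positive proportions were obtained by David, Florea and Lal\'in \cite{DFL}.

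Characters of order $p$ in characteristic $p$ behave differently, because all of their ramification is wild. Their zeros and moments have been studied by Entin \cite{Entin}, Bucur--David--Feigon--Lal\'in \cite{BDFL}, Entin--Pirani \cite{EP} and Florea--Jones--Lal\'in \cite{FJL}. These results agree with the random matrix predictions, but they do not give density one. To imitate the quadratic case one would work $p$-adically. However, $\sqrt q$ is not a $p$-adic unit, so this eigenvalue does not appear in $p$-adic \'etale cohomology.

In this article we prove density-one non-vanishing for the family of all characters of order $p$ of $\F_q(x)$, for every odd $q$. We know of no earlier result of this strength for that family.

\subsection{Main Results}

Let $p$ be an odd prime, let $q=p^a$, and let $\psi$ be a non-trivial additive character of $\F_p$. We write $k_Q$ for the residue field of a place $Q$ of $\F_q(x)$. By Artin--Schreier theory, the characters of order dividing $p$ of the absolute Galois group of $\F_q(x)$ correspond to the classes of $f\in\F_q(x)$ modulo functions of the form $g^p-g$. Such a class is given by a constant, taken in a group of order $p$, and finitely many polar parts in which every exponent is prime to $p$. We always use these representatives, and we write $d_Q$ for the order of the pole at $Q$. The character $\chi_f$ has $L$-function
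\[
L(s,\chi_f)=\prod_{Q\text{ not a pole}}\Bigl(1-\psi\bigl(\Tr_{k_Q/\F_p}f(Q)\bigr)|k_Q|^{-s}\Bigr)^{-1}.
\]

\begin{definition}
The \emph{conductor degree} of $f$ is $\sum_Q(d_Q+1)\deg Q$, where $Q$ runs over the poles of $f$. We let $\calF_n$ denote the set of classes of conductor degree $n$.
\end{definition}

For $n>0$ and $f\in\calF_n$, the function $L(s,\chi_f)$ is a polynomial of degree $n-2$ in $q^{-s}$. Our main theorem is the following.

\begin{theorem}\label{t:central}
For every odd prime power $q$, as $n\to\infty$ we have
\[
\frac{\#\{f\in\calF_n: L(\tfrac12,\chi_f)=0\}}{\#\calF_n}=O_q\bigl(n^{-1/60}\bigr).
\]
\end{theorem}

\begin{example}
There can be infinitely many exceptions. Let $q\equiv1\pmod4$ and $A\in\F_q^\times$. The only reciprocal root for $f=Ax^2$ is the negative of a quadratic Gauss sum, and it equals $\sqrt q$ for half of the values of $A$. This root persists under pullback. For such $A$ we therefore have $L(\frac12,\chi_{Ag^2})=0$ for every non-constant $g\in\F_q(x)$.
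\end{example}

\begin{remark}
Newton polygons alone do not prove Theorem \ref{t:central}. If every pole of $f$ has order at most $2$, then the slope $\frac12$ occurs once for each geometric double pole \cite{Zhu}.
\end{remark}

\subsubsection{Supersingular Factors}

The same proof applies to all supersingular eigenvalues.

\begin{theorem}\label{t:general}
Suppose that $q^{s-1/2}$ is a root of unity. There is a constant $c_0=c_0(q,s)>0$ such that $L(s,\chi_f)=0$ for a proportion $O_{q,s}(n^{-c_0})$ of the $f\in\calF_n$.
\end{theorem}

Let $C_f$ be the smooth projective model of $y^p-y=f(x)$. For $f\in\calF_n$ it has genus $(p-1)(n-2)/2$.

\begin{corollary}\label{c:ss}
Let $\mathcal A/\F_q$ be a supersingular abelian variety. For a proportion of the $f\in\calF_n$ that tends to $1$, we have $\Hom_{\F_q}(\mathrm{Jac}(C_f),\mathcal A)=0$, and so $\mathcal A(\F_q(C_f))=\mathcal A(\F_q)$.
\end{corollary}

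\subsection{Outline of Proof}

\paragraph{The Dwork Operator}
A central zero gives an eigenvector of slope $\frac12$ for a Dwork operator. As in the work of Zhu \cite{Zhu} and of Kramer-Miller and Upton \cite{KMU} on Newton polygons, we treat this operator as a perturbation of a direct sum of local operators, one for each pole. The estimates that we need are proved in \S\ref{s:dwork}.

\paragraph{Variation at a Double Pole}
Almost every $f$ has a double pole $P$ of degree at least $\sqrt n$. Write the polar part there as $At^{-2}+bt^{-1}$, and let $b$ vary. Let $\pi^{p-1}=-p$. At the other poles, each finite difference in $b$ gains a factor of $\pi$. At $P$ it gains only $\pi^{1/2}$, which reflects the critical value $-b^2/4A$ of the polar part. The terms of highest degree in $b$ are therefore local at $P$. In \S\ref{s:double} we compute them and show that they have large rank.

\paragraph{Passing to a Small Matrix}
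In \S\ref{s:global} we reduce the eigenvector equation to the singularity of a matrix $M(b)$ whose average size is $O(\log n)$. The obstacle is that poles of order between $3$ and $p-1$ can make the operator very degenerate modulo $\pi$. We show that almost all of this degeneracy disappears modulo $\pi^2$. Finally, the rank estimate shows that suitable $\pi$-adic digits of $M(b)$ each halve the probability that a kernel vector survives. This level-by-level strategy is the one used in \cite{Smith,KPS,Shen}. Here the equidistribution comes from the bias of multilinear forms, which we treat first, in \S\ref{s:poly}.

\subsection{Future Work}

Our method needs a double pole of large degree. It therefore says nothing about $p=2$, or about the thin subfamily in which $f$ is a polynomial. We also leave open the remaining points of the critical line and the case of base curves of positive genus.

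\section{\texorpdfstring{$p$}{p}-adic Polynomial Maps}\label{s:poly}

In this section $\calO$ is the ring of integers of a finite extension of $\Q_p$. Its maximal ideal is $\frakm$, and its residue field $\F$ has degree $e$ over $\F_p$. We fix a non-zero $\pi\in\frakm$ with a square root in $\calO$, and normalize valuations by $v(\pi)=1$. Norms on Banach spaces over $\calO[1/p]$, including operator norms, are written additively as $v$. An element is \emph{integral} if $v\geq0$. Its \emph{reduction}, denoted by a bar, is its class modulo the elements with $v>0$. We let $W$ be a finite free $\Z_p$-module, with its Haar probability measure.

\subsection{Finite Differences and Symbols}

For a function $F$ from $W$ to a Banach space, put $\Delta_hF(b)=F(b+h)-F(b)$.

\begin{definition}
For $\theta\in\{\frac12,1\}$, let
\[
v_\theta(F)=\inf\bigl\{v(\Delta_{b_1}\cdots\Delta_{b_m}F(b))-\theta m\ :\ m\geq0,\ b,b_1,\dots,b_m\in W\bigr\}.
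\]
We say that $F$ is \emph{slow} if $v_1(F)\geq0$.
\end{definition}

Suppose that $v_{1/2}(F)\geq0$. The formula $F(b+p^Nh)=\sum_m\binom{p^N}{m}\Delta_h^mF(b)$ shows that $F$ is continuous. The reduction of $\pi^{-m/2}\Delta_{b_1}\cdots\Delta_{b_m}F(b)$ is independent of $b$, because one more difference gains $\pi^{1/2}$. It is therefore an $m$-linear function $F_m(b_1,\dots,b_m)$ on $W/pW$. Given $b_1,\dots,b_m$, introduce commuting variables $\eps_i$ with $\eps_i^2=0$. The \emph{symbol} of $F$ is
\[
F^\sharp=\sum_{I\subseteq\{1,\dots,m\}}F_{|I|}\bigl((b_i)_{i\in I}\bigr)\prod_{i\in I}\eps_i .
\]
The symbol of a slow function is its reduction, which is constant.

\begin{lemma}\label{l:calculus}
Let $F$ be operator-valued, and let $G$ be operator-valued or vector-valued.
\begin{enumerate}
\item We have $v_\theta(FG)\geq v_\theta(F)+v_\theta(G)$. If $v_{1/2}(F),v_{1/2}(G)\geq0$, then $(FG)^\sharp=F^\sharp G^\sharp$.
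\item If $v_\theta(F)\geq0$ and $F(0)$ has an integral inverse, then so does every $F(b)$, and $v_\theta(F^{-1})\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Delta_I=\prod_{i\in I}\Delta_{b_i}$. The first part follows from the Leibniz rule
\[
\Delta_{\{1,\dots,m\}}(FG)(b)=\sum_I\Delta_IF\Bigl(b+\sum_{j\notin I}b_j\Bigr)\,\Delta_{I^c}G(b).
\]
In the second part, $F(b)$ has an integral inverse because $v(F(b)-F(0))>0$. Apply the Leibniz rule to $FF^{-1}=1$, solve for the term with $I=\emptyset$, and use induction on $m$.
\end{proof}

\subsection{Bias and Geometric Rank}

Let $T$ be an $m$-linear form over a finite field of characteristic $p$. Let $Z(T)$ be the affine variety of tuples $(b_2,\dots,b_m)$ such that $T(\cdot,b_2,\dots,b_m)=0$. The \emph{bias} of $T$ is the mean of $\psi(\Tr T)$, which equals the proportion of rational tuples lying in $Z(T)$. The \emph{geometric rank} $\GR(T)$ is the codimension of $Z(T)$ \cite{KMZ}. It is unchanged by field extension. Since $Z(T)$ is a cone, it does not increase when the arguments of $T$ are composed with linear maps. We will use the inequality of Lovett \cite{Lovett}:
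\begin{equation}\label{eq:lovett}
\bias(T+T')\geq\bias(T)\bias(T').
\end{equation}

Bounds of the following shape are known \cite{BL,CY,MZ}. We include a proof because we need the dependence on $m$. It combines the field extension argument of \cite{CY,MZ} with interpolation in a tower of fields, as in \cite{Bshouty}.

\begin{lemma}\label{l:bias}
If $T$ is an $m$-linear form over $\F_p$ and $m\geq3$, then $\bias(T)\leq\exp(-21^{-m}\GR(T))$.
\end{lemma}
\begin{proof}
Write $T_N$ for the extension of $T$ to $\F_N$, and let $\F_{N^2}=\F_N(\vartheta)$. Divide the arguments into $G=\lceil m/(N-1)\rceil$ groups of size at most $N-1$, and let $g(i)$ be the group containing $i$. The polynomial
\[
T_N(b_1+X_{g(1)}b_1',\dots,b_m+X_{g(m)}b_m')
\]
has degree less than $N$ in each of $X_1,\dots,X_G$. Its value at $(\vartheta,\dots,\vartheta)$ is thus a fixed linear combination of its values on $\F_N^G$. Hence $\Tr_{\F_{N^2}/\F_N}T_{N^2}$ is a sum of $N^G$ multiples of pullbacks of $T_N$ along surjective linear maps. By \eqref{eq:lovett}, we have $\bias(T_{N^2})\geq\bias(T_N)^{N^G}$.

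Apply this to those $N\in\{p,p^2,p^4,\dots\}$ that are less than $m^2$. For these we have $\prod N\leq m^4$ and $\sum\log N/(N-1)<1$. The product of the exponents $N^G$ is therefore at most $m^4\exp(m)\leq21^m$. We conclude that $\bias(T)^{21^m}\leq\bias(T_N)$ for some $N\geq m^2$.

Let $g=\GR(T)$. Over $\Fbar$, $g$ general combinations of the equations of $Z(T)$ define a variety of pure codimension $g$ and degree at most $(m-1)^g$. An affine variety of pure dimension $\delta$ and degree $\delta'$ has at most $\delta'N^\delta$ points with coordinates in $\F_N$. Thus $\bias(T_N)\leq((m-1)/N)^g\leq\exp(-g)$.
\end{proof}

\subsection{A Criterion for Non-Singularity}

Consider a function $M:W\to\Mat_r(\calO)$ of the form
\begin{equation}\label{eq:shape}
M=M'+\pi^2M'',\qquad M'\text{ slow},\quad v_{1/2}(M'')\geq0.
\end{equation}
Let $Z_k$ be the set of $b$ such that $M(b)\bv\equiv0\pmod{\pi^{k+2}}$ for some $\bv\in\calO^r$ with $\overline\bv\neq0$. These sets decrease with $k$, and they all contain the zero set of $\det M$.

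\begin{proposition}\label{p:halving}
Let $k\geq3$. For $\bv,\bw\in\F^r$, let $T_{\bw,\bv}$ be the $2k$-linear form $\Tr_{\F/\F_p}(\bw^{t}M''_{2k}\bv)$. Suppose that, for each $\bv\neq0$, we have $\GR(T_{\bw,\bv})\geq g$ for all but at most $p^{\lfloor e/2\rfloor}$ vectors $\bw$. Then
\[
\Prob(Z_{k+1})\leq\tfrac12\Prob(Z_k)+\exp\bigl(Ckr^2-42^{-2k}g\bigr),
\]
where $C$ depends only on $\calO$ and $\pi$.
\end{proposition}
\begin{proof}
Fix a value $M_0$ of $M$ modulo $\pi^{k+2}$ that occurs on $Z_k$. The hypothesis is invariant under constant changes of bases. We may thus assume that $M_0$ is diagonal, and that exactly its last $r'\geq1$ diagonal entries vanish. When $M(b)\equiv M_0$, let $N(b)\in\Mat_{r'}(\F)$ be the reduction of $\pi^{-k-2}$ times the lower right block of $M(b)$. If such a $b$ lies in $Z_{k+1}$, then the first $r-r'$ coordinates of the corresponding vector lie in $\frakm$, and it follows that $N(b)$ is singular.

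Regard $\F^{r'}$ as the span of the last $r'$ coordinates. For non-zero $\bv\in\F^{r'}$ we have
\begin{equation}\label{eq:fourier}
\Prob(M\equiv M_0,\ N\bv=0)=|\F|^{-r'}\sum_{\bw\in\F^{r'}}\mathbb E\bigl[\one_{M\equiv M_0}\,\psi(\Tr\bw^tN\bv)\bigr].
\end{equation}
We sum this over the lines in $\F^{r'}$. The exceptional vectors $\bw$ contribute at most
\[
\frac{p^{\lfloor e/2\rfloor}}{p^e-1}\Prob(M\equiv M_0)\leq\tfrac12\Prob(M\equiv M_0).
\]

Now let $\bw$ be non-exceptional. Consider the characters $\eta$ of $\Mat_r(\calO/\pi^{k+2}\frakm)$ that satisfy $\eta(\pi^{k+2}X)=\psi(\Tr\bw^t\overline X\bv)$. The function inside the expectation in \eqref{eq:fourier} is an average of the functions $\eta(M)$, with coefficients of absolute value $1$. Applying the Cauchy--Schwarz inequality $2k$ times gives
\[
|\mathbb E\,\eta(M(b))|^{2^{2k}}\leq\mathbb E\,\eta\bigl(\Delta_{b_1}\cdots\Delta_{b_{2k}}M(b)\bigr)=\bias(T_{\bw,\bv}).
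\]
Here $M'$ does not contribute, because $2k>k+2$. By Lemma \ref{l:bias}, the expectation in \eqref{eq:fourier} is at most $\exp(-42^{-2k}g)$ in absolute value. There are at most $\exp(Ckr^2)$ pairs $(M_0,\bv)$, and the proposition follows.
\end{proof}

\section{Dwork Operators}\label{s:dwork}

For the rest of the article we fix $\alpha=\zeta\sqrt q$, where $\zeta$ is a root of unity. We say that $\alpha$ is a \emph{root for $f$} if $L(s,\chi_f)=0$ when $q^s=\alpha$. Implied constants may depend on $q$ and $\alpha$.

\subsection{Liftings and Splitting Functions}

Fix an embedding $\overline\Q\to\overline\Q_p$. Choose $\pi$ with $\pi^{p-1}=-p$ such that Dwork's series $\theta(X)=\exp(\pi(X-X^p))$ has $\theta(1)=\psi(1)$. Put
\[
\lambda=\frac{p-1}{2},\qquad\rho=\frac{\pi^{a\lambda}}{\alpha}.
\]
Then $\rho^2=\pm\zeta^{-2}$, so $\rho$ is a root of unity. Let $\calO$ be the ring of integers of $\Q_p(\pi^{1/2},\rho)$. The field $\Q_p(\pi,\rho)$ is cyclotomic, and $\pi$ has odd order at its maximal ideal. Hence the residue field of $\calO$ is $\F=\F_p(\overline\rho)$. Since $\Z_q$ is unramified over $\Z_p$, we can fix a unit $c\in\calO\otimes_{\Z_p}\Z_q$ whose norm to $\calO$ is $\rho$.

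For a place $Q$, put $W_Q=W(k_Q)$, $\calO_Q=\calO\otimes_{\Z_p}W_Q$ and $\Obar_Q=\F\otimes_{\F_p}k_Q$. Our local parameter is $t=1/x$ at $\infty$. At a finite place it is $t=x-\xi_Q$, where $\xi_Q\in W_Q$ is the Teichm\"uller lifting of the class of $x$. Let $\calE_Q$ be the $p$-adic completion of $\calO_Q(\!(t)\!)$, with its Gauss valuation $v$. Let $\sigma$ be the $\calO$-linear lifting of Frobenius with $\sigma(x)=x^p$. At every place,
\begin{equation}\label{eq:sigmat}
t^{-p}\sigma(t)\in1+pt^{1-p}W_Q[t].
\end{equation}

We expand a differential form at $Q$ as $\sum_j\omega_jt^{-j}\,dt/t$. Its \emph{polar part} is the sum over $j\geq0$ if $Q$ is finite, and over $j\geq1$ if $Q=\infty$. The form is \emph{regular} at $Q$ if its polar part is zero. Thus a regular form may have a simple pole at $\infty$. We identify a polar part with the global form obtained by taking its trace from $W_Q$ to $\Z_q$. This form has the given polar part at $Q$ and is regular elsewhere. If the polar part is integral, then so are all of its expansions. In the same way, by lifting the constant and the polar parts of $f$, we lift $f$ to a rational function $\tilde f$ with the same pole orders.

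We use Dwork's splitting function
\[
E(F)=\exp\bigl(\pi(F-\sigma F)\bigr):=\theta(F)\exp\bigl(\pi(F^p-\sigma F)\bigr).
\]
It satisfies $E(F+F')=E(F)E(F')$ and $E(F)\equiv1\pmod\pi$. Since $\sigma(t)$ need not be $t^p$, its growth requires some care. For $d\geq1$ and $l\in\Z$, put
\[
\mu_d'(l)=p+\frac{\max(0,\,l-pd-p+1)}{pd},\qquad\mu_d(l)=\min\Bigl(\frac{\max(0,l)}{d},\ \mu_d'(l)\Bigr).
\]
The function $\mu_d$ is non-decreasing, and $\mu_d(l)/l$ is non-increasing for $l>0$. Hence $\mu_d$ is subadditive. It equals $l/d$ for $0\leq l\leq pd$, and $0\leq\mu_d(l)-l/(pd)\leq p$ for $l\geq0$. Let $\AH(X)=\exp(\sum_{n\geq0}X^{p^n}/p^n)\in\Z_p\llbracket X\rrbracket$ be the Artin--Hasse series.

\begin{lemma}\label{l:growth}
Let $F\in t^{-d}W_Q\llbracket t\rrbracket$. Then $E(F)=\AH(\pi F)(1+G)$, where the coefficient of $t^{-l}$ in $G$ has valuation at least $\lceil\mu_d'(l)\rceil$. For $i\geq0$, the coefficient of $t^{-l}$ in $(t^{-p}\sigma(t))^iE(F)$ has valuation at least $\lceil\mu_d(l)\rceil$.
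\end{lemma}
\begin{proof}
We have $1+G=\exp(Y)$, where
\[
Y=\pi(F^p-\sigma F)-\sum_{n\geq2}(\pi F)^{p^n}/p^n.
\]
Expand $\sigma F=\sigma(t)^{-d}\sigma(t^dF)$ by \eqref{eq:sigmat}, and use $\sigma(t^dF)\equiv(t^dF)^p\pmod p$. This writes $\pi(F^p-\sigma F)$ as a sum, over $n\geq1$, of series with valuation at least $1+n(p-1)$ and pole order at most $pd+n(p-1)$. For $n\geq2$, the term $(\pi F)^{p^n}/p^n$ has pole order at most $p^nd$ and valuation at least $p^n-n(p-1)\geq p^{n-1}+p-1$.

Thus the coefficient of $t^{-l}$ in $Y$ has valuation at least $p$, and at least $\beta+l/(pd)$, where $\beta=p-1-(p-1)/(pd)>1$. Since $v(n!)\leq n-1$, both bounds hold for $Y^n/n!$ for every $n\geq1$. Their maximum is $\mu_d'(l)$. We may round up because all coefficients lie in $W_Q[\pi]$. The second claim follows from \eqref{eq:sigmat} and subadditivity.
\end{proof}

\subsection{The Eigenvector Equation}

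Let $S$ consist of $\infty$ and the poles of $f$. If $\infty$ is not a pole, we set $d_\infty=1$ from now on; this convention does not affect the conductor degree. Let $\Omega^\dagger$ be the space of overconvergent forms on $\mathbb P^1\setminus S$, with scalars extended from $\Z_p$ to $\calO[1/p]$. Its elements are the sums of polar parts at the places of $S$ with $v(\omega_j)\geq\epsilon j-O(1)$ for some $\epsilon>0$.

Let $U_p$ be the $\sigma^{-1}$-linear trace operator on forms that lifts the Cartier operator. It satisfies $U_p(\sigma(g)\omega)=gU_p(\omega)$ and $\Res_QU_p=\sigma^{-1}\Res_Q$. We define
\[
U=U_p\circ cE(\tilde f).
\]
The coefficients of $U\omega$ at $Q$ are then
\begin{equation}\label{eq:U}
(U\omega)_i=\sigma^{-1}\Res_Q\bigl(\sigma(t)^icE(\tilde f)\,\omega\bigr).
\end{equation}

\begin{proposition}\label{p:eigen}
If $\alpha$ is a root for $f$, then $U\omega=\pi^\lambda\omega$ for some non-zero $\omega\in\Omega^\dagger$. At each $Q\in S$ we have $v(\omega_j)\geq j/(pd_Q)-O_\omega(1)$.
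\end{proposition}
\begin{proof}
We use the trace formula of Reich and Monsky \cite{Reich,Monsky}. It states that the operator $(U_p\circ E(\tilde f))^a$ is nuclear on overconvergent forms, and that the $L$-function of $\chi_f$ on $\mathbb P^1\setminus S$ is its Fredholm determinant divided by an entire function of $q^{-s}$. This $L$-function is $L(s,\chi_f)$ times a polynomial in $q^{-s}$. Hence $\alpha$ is an eigenvalue of the operator, and $\rho\alpha=\pi^{a\lambda}$ is an eigenvalue of $U^a$. On the eigenspace, $\pi^{-\lambda}U$ defines a semilinear action of $\mathrm{Gal}(\Q_q/\Q_p)$. By Galois descent it has a non-zero fixed vector.

Suppose that $v(\omega_j)\geq\epsilon j-O(1)$ with $0<\epsilon\leq1/(pd_Q)$. Then \eqref{eq:U} and Lemma \ref{l:growth} give $v((U\omega)_i)\geq p\epsilon i-O(1)$. Finitely many repetitions prove the second claim.
\end{proof}

\subsection{Local Matrices}\label{ss:local}

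Fix a function $f_0$ and a lifting $\tilde f_0$, and put $E_0=E(\tilde f_0)$. Let $S_0$ consist of $\infty$ and the poles of $f_0$. Fix $Q\in S_0$ and write $d=d_Q$. For $j\in\Z$, put
\[
\nu(j)=\lceil\mu_d(j-d+1)\rceil,\qquad\be_j=\pi^{\nu(j)}t^{-j}\,dt/t.
\]
Then $\nu(j)=0$ for $j<d$. For $j\geq0$ we have $\nu(j)\leq\lfloor j/d\rfloor$, with equality if $j<(p+1)d$. Let $H_Q$ be the module of polar parts $\sum y_j\be_j$ with arbitrary $y_j\in\calO_Q$, valued by $\inf v(y_j)$.

\begin{definition}
Let $i$ be an index occurring in polar parts at $Q$. If $i<d$, write $pi=h_id+w_i$ with $0\leq w_i<d$. We call $i$ \emph{low} if $i<d$ and $h_i<\lambda$, \emph{middle} if $i<d$ and $h_i=\lambda$, and \emph{high} otherwise. Put $n_i=h_i$ if $i$ is low, and $n_i=\lambda$ otherwise.
\end{definition}

The $w_i$ are distinct because $p\nmid d$. For a local form $\omega$, let $N_Q(\omega)$ be the polar part of $U_p(cE_0\omega)$ with its $i$th coefficient divided by $\pi^{n_i}$. We define $N_{ij}$, for $j\in\Z$, by $N_Q(y\be_j)=\sum_i\sigma^{-1}(N_{ij}y)\be_i$. Let $G_h(\delta)$ be the coefficient of $t^\delta$ in $(t^d\tilde f_0)^h/h!$. We use the same notation for its reduction.

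\begin{lemma}\label{l:entries}
The following hold.
\begin{enumerate}
\item If $i$ is not high, then $N_{ij}$ is integral. It is divisible by $\pi$ unless
\begin{equation}\label{eq:support}
0\leq j<(h_i+1)d\quad\text{and}\quad(j\bmod d)\geq w_i.
\end{equation}
\item If $i<d$ is high, then $v(N_{ij})\geq h_i-\lambda$, and $v(N_{ij})\geq h_i-\lambda+1$ for $j<w_i$. If $i\geq d$, then $v(N_{ij})\geq\lambda$.
\item Let $\omega$ be integral and regular at $Q$. Then $N_Q(\omega)\in\pi H_Q$. If $i$ is high and $d\nmid i$, the $i$th coordinate of $\pi^{-1}N_Q(\omega)$ reduces to zero. If $i$ is not high, it reduces to
\[
\sigma^{-1}\Res_Q\bigl(\overline c\,t^{pi}f_0^{h_i+1}\,\overline\omega\bigr)/(h_i+1)!.
\]
\item Let $i<d$ and $0\leq j<d$, and put $h=\lceil(pi-j)/d\rceil$. If $h\leq p-2$, then
\[
\pi^{n_i-h}N_{ij}\equiv c\,G_h(hd-pi+j)\pmod\pi.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:U} and Lemma \ref{l:growth},
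\begin{equation}\label{eq:basic}
v(N_{ij})+n_i\geq\lceil\mu_d(pi-j)\rceil+\nu(j)-\nu(i).
\end{equation}
Let $i<d$. For $0\leq j\leq pi$, the right side is $h_i+\lceil(w_i-(j\bmod d))/d\rceil$. For $j>pi$ it is at least $h_i$. For $j<0$ and for $j\geq(h_i+1)d$ it is at least $h_i+1$. This proves (1) and the first half of (2).

Let $i\geq d$, and put $k=\lfloor i/d\rfloor$. By subadditivity, the right side of \eqref{eq:basic} is at least $\nu(pi)-k$. Both terms in the minimum that defines $\mu_d(pkd-d+1)$ exceed $p+k-2$. Hence $\nu(pi)-k\geq p-1=2\lambda$, which finishes (2). If $d\nmid i$, then $\mu_d(pi)\geq\mu_d(pkd+p)>p+k-1$. For $j\leq0$, the right side of \eqref{eq:basic} is then at least $p\geq\lambda+2$. These bounds give the first two claims of (3).

By Lemma \ref{l:growth} we have $E_0\equiv\sum_{h<p}(\pi\tilde f_0)^h/h!\pmod{\pi^p}$. We also have $\sigma(t)^i\equiv t^{pi}\pmod{\pi^{p-1}}$, and (4) follows. For a regular form $\omega$,
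\[
\Res_Q\bigl((\sigma(t)^i-t^{pi})E_0\omega\bigr)=\Res_Q\bigl((\sigma(t)^i-t^{pi})(E_0-1)\omega\bigr)\equiv0\pmod{\pi^p}.
\]
Moreover $t^{pi}\tilde f_0^{\,h}\omega$ has no residue when $h\leq h_i$. If $i$ is not high, then $h_i+2\leq p$, so we obtain the last claim of (3).
\end{proof}

We put $H=\bigoplus_{Q\in S_0}H_Q$, and view its elements as global forms.

\section{Variation at a Double Pole}\label{s:double}

We keep the function $f_0$ of \S\ref{ss:local}. Let $P\notin S_0$ be a place, put $D=[k_P:\F_p]$, and let $A\in k_P^\times$ have lifting $\tilde A\in W_P$. In this section $t$ is the parameter at $P$. For $b\in W_P$, put
\[
\phi_b=\Tr_{W_P/\Z_q}(\tilde At^{-2}+bt^{-1}),\qquad C_b=E(\phi_b),\qquad E=E_0C_b.
\]
Let $f_b$ be the reduction of $\tilde f_0+\phi_b$, and let $U$ be its Dwork operator. We apply \S\ref{s:poly} with $W=W_P$. By multiplicativity,
\begin{equation}\label{eq:differences}
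\Delta_{b_1}\cdots\Delta_{b_m}C_b=C_b\prod_{i=1}^m\bigl(E(\Tr(b_it^{-1}))-1\bigr).
\end{equation}
Hence $C_b$ is slow for the Gauss valuation. At $Q\in S_0$, each factor of the product lies in $\pi\calO_Q\llbracket t_Q\rrbracket$, where $t_Q$ is the parameter at $Q$. So multiplication by $C_b$ is also slow in the coordinates $\be_j$ at $Q$.

\begin{definition}
Let $\gamma=\overline cA^\lambda/\lambda!\in\Obar_P^\times$, and let $\Nm\gamma\in\F$ be its norm. The pair $(P,A)$ is \emph{admissible} if $\deg P$ is prime to the order of $\rho$ and $\Nm\gamma\neq1$.
\end{definition}

We have $\Nm\gamma=\pm\overline\rho^{\,\deg P}(\lambda!)^{-D}$, where the sign is the quadratic character of $A$. Suppose that $\deg P$ is prime to the order of $\rho$. Then $\Nm\gamma$ generates $\F$ over $\F_p$, and at least half of all $A$ are admissible. For the rest of this section we assume that $(P,A)$ is admissible.

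\subsection{Solving the Local Equations}

Given $b_1,\dots,b_m\in k_P$, let $\beta_n$ be the $n$th elementary symmetric polynomial in the $\eps_ib_i$. We let $\sigma$ fix the $\eps_i$. For $\omega\in H$, let $\omega(P)\in\Obar_P$ be the reduction of the value of $\omega/dx$ at $P$.

\begin{proposition}\label{p:solve}
There are linear maps $R_b,S_b$ from $H$ to the polar parts at $P$, taken with the Gauss valuation, that have the following properties.
\begin{enumerate}
\item Let $\omega\in H$, and let $\omega'$ be a polar part at $P$ with $v(\omega_j')\geq j/(2p)-O(1)$. If $(U-\pi^\lambda)(\omega+\omega')$ is regular at $P$, then $\omega'=R_b\omega+\pi S_b\omega$.
\item The function $R$ is slow and vanishes modulo $\pi$, and $v_{1/2}(S)\geq0$.
\item The symbol of $S_b\omega$ is $yt^{-2}dt$, where $y\in\Obar_P[\eps_1,\dots,\eps_m]$ is the unique solution of
\begin{equation}\label{eq:symbol}
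\sigma(y)=\gamma(uy+u'g),\qquad g=2A\,\omega(P).
\end{equation}
Here each of $u,u'$ equals $1-\beta_2/(2A)$ plus a fixed $k_P$-linear combination of the $\beta_n$ with $n\geq3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\mu=\mu_2$. Define $v^*(\sum c_lt^{-l})=\inf(v(c_l)-\mu(l))$, and $v^*(F\,dt)=v^*(F)$. The corresponding norm is submultiplicative. By Lemma \ref{l:growth}, both $E$ and $t^{-p}\sigma(t)$ have $v^*\geq0$. We have $\lceil\mu_1'(l)\rceil\geq\mu(l)+\frac12$, as one checks separately for $l<2p$, for $2p\leq l<3p$, and for $l\geq3p$. The same lemma with $d=1$ therefore gives $v^*(E(\Tr(bt^{-1}))-1)\geq\frac12$. By \eqref{eq:differences}, we have $v_{1/2}(E)\geq0$ with respect to $v^*$.

Consider the map
\begin{equation}\label{eq:red}
\{v^*\geq0\}\to\Obar_P[T]/(T^{p+2}),\qquad\sum c_lt^{-l}\mapsto\sum_{l=0}^{p+1}\overline{\pi^{-l/2}c_l}\,T^l.
\end{equation}
It is a ring homomorphism, because $\mu(l)=l/2$ for $0\leq l\leq p+2$. It sends $t^{-p}\sigma(t)$ to $1$. It kills the series $G$ of Lemma \ref{l:growth}, whose coefficients have valuation at least $p$. Hence it sends the symbol of $E$ to
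\[
\exp(AT^2)\prod_i(1+\eps_ib_iT)=\sum_n\mathsf E_nT^n,\qquad\mathsf E_n=\sum_j\frac{A^j}{j!}\beta_{n-2j}.
\]

Write $\omega'=\sum_{l\geq1}c_lt^{-l}dt$, and let $F\,dt$ be the expansion at $P$ of the global form $\omega+\omega'$. The Galois conjugates in the trace that defines $\omega'$ contribute to $F$ a power series of valuation at least $v^*(\omega')+\frac12$. By \eqref{eq:U}, the hypothesis of (1) says that
\begin{equation}\label{eq:localsystem}
\sigma^{-1}\Bigl(\text{coefficient of }t^{-p(l-1)-1}\text{ in }(t^{-p}\sigma(t))^{l-1}cEF\Bigr)=\pi^\lambda c_l\qquad(l\geq1).
\end{equation}
The difference $\mu(p(l-1)+1)-\mu(l)$ equals $0$ for $l=1$ and $\lambda$ for $l=2$. It equals $p-\frac32$ for $l=3$ and $p-2+\frac1p$ for $l\geq4$. The last two values are at least $\lambda+\frac1p$.

Divide the equations with $l\geq2$ by $\pi^\lambda$. The system becomes $K_b\omega'=K_b'\omega$, where $v_{1/2}(K),v_{1/2}(K')\geq0$ with respect to $v^*$. For $l\leq p+1$, put $y_l=\pi^{-l/2}c_l$. Modulo operators of positive valuation, $K_0$ is block triangular in $y_1$, $y_2$ and $(c_l)_{l\geq3}$. Its diagonal blocks are
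\[
y_1\mapsto\sigma^{-1}(\overline cy_1),\qquad y_2\mapsto\sigma^{-1}(\gamma y_2)-y_2,\qquad-1.
\]
The second block is invertible because $\Nm\gamma\neq1$. This also shows that \eqref{eq:symbol} has a unique solution. By Lemma \ref{l:calculus}, $\omega'=K_b^{-1}K_b'\omega$, and this operator has $v_{1/2}\geq0$ with respect to $v^*$.

Now take symbols in \eqref{eq:localsystem} and apply \eqref{eq:red}. The part of $\omega'$ with $l\geq3$ has symbol zero. The first two equations become
\[
y_1^\sharp=-\beta_1\omega(P),\qquad\sigma(y_2^\sharp)=\overline c\,\bigl(\mathsf E_{p-1}y_2^\sharp+(\mathsf E_{p+1}-\beta_1\mathsf E_p)\,\omega(P)\bigr).
\]
We have $\beta_1\beta_n=(n+1)\beta_{n+1}$, and $\lambda=-\frac12$ in $\F_p$. Up to multiples of the $\beta_n$ with $n\geq3$, it follows that
\[
\mathsf E_{p-1}=\frac{A^\lambda}{\lambda!}\Bigl(1-\frac{\beta_2}{2A}\Bigr),\qquad\mathsf E_{p+1}-\beta_1\mathsf E_p=2A\cdot\frac{A^\lambda}{\lambda!}\Bigl(1-\frac{\beta_2}{2A}\Bigr).
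\]
Thus $y_2^\sharp$ satisfies \eqref{eq:symbol}.

We return to the Gauss valuation. Let $\omega''$ be the part of $\omega'$ with $l\geq2$. Then $\pi^{-1}\omega''$ has $v_{1/2}\geq0$ and symbol $y_2^\sharp t^{-2}dt$. The equation with $l=1$ reads $\sigma^{-1}\Res_P(cE(\omega+\omega'))=\pi^\lambda c_1$. Here $E$ is slow and congruent to $1$ modulo $\pi$, and $\omega+\omega''$ has no residue at $P$. Solving for $c_1$ gives $c_1dt/t=R_b(\omega+\omega'')$, where $R$ is slow and vanishes modulo $\pi$. We take $S_b\omega=(1+R_b)\pi^{-1}\omega''$.
\end{proof}

\subsection{The Rank of the Symbol}

Fix a non-zero $g\in\Obar_P$ and an odd integer $k\geq3$, and let $m=2k$. Let $y$ solve \eqref{eq:symbol}. For $h\in\Obar_P$, let $T_h(b_1,\dots,b_m)$ be the coefficient of $\eps_1\cdots\eps_m$ in $\Tr_{\Obar_P/\F_p}(hy)$. This is an $m$-linear form on the $\F_p$-vector space $k_P$.

\begin{proposition}\label{p:rank}
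For all but at most $p^{\lfloor e/2\rfloor}$ values of $h$, we have
\[
\GR(T_h)\geq\Bigl\lfloor\frac{D}{2k+4e}\Bigr\rfloor-2e.
\]
\end{proposition}

To prove this we extend scalars to $\Fbar$. Identify $k_P\otimes\Fbar$ with the sequences of period $D$, so that $b\in k_P$ becomes $(b^{p^l})_{l\in\Z}$. Then $\sigma$ is the shift $(\sigma b)_l=b_{l+1}$. An element of $\Obar_P\otimes\Fbar$ gives one such sequence for each embedding $\tau:\F\to\Fbar$. Choose non-zero $\Gamma_l^\tau$ with $\Gamma_{l+1}^\tau=\gamma_l^\tau\Gamma_l^\tau$, and put
\[
\mathsf H_l^\tau=h_l^\tau\Gamma_l^\tau,\qquad\mathsf G_l^\tau=g_l^\tau/\Gamma_l^\tau,\qquad\Sigma(l,l')=\sum_\tau\bigl(\mathsf H_l^\tau\mathsf G_{l'}^\tau+\mathsf G_l^\tau\mathsf H_{l'}^\tau\bigr).
\]
Let $N_\tau=\tau(\Nm\gamma)$. These numbers are distinct, since $\Nm\gamma$ generates $\F$. The shift by $D$ multiplies $\mathsf H^\tau$ by $N_\tau$ and $\mathsf G^\tau$ by $N_\tau^{-1}$. No $\mathsf G^\tau$ is the zero sequence.

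\begin{lemma}\label{l:sigma}
For all but at most $p^{\lfloor e/2\rfloor}$ values of $h$, there is an integer $j$ with $k\leq j<k+4e$ such that $\Sigma(l,l+j)\neq0$ for every $l$.
\end{lemma}
\begin{proof}
We first bound the space of $h\in\Obar_P\otimes\Fbar$ for which $\Sigma=0$. Decompose $\Sigma$ under the shift by $D$ in its first variable. The component with eigenvalue $N_\tau$ is
\[
\mathsf H^\tau\otimes\mathsf G^\tau+\mathsf G^{\tau'}\otimes\mathsf H^{\tau'},\qquad\text{where }N_\tau N_{\tau'}=1.
\]
The second term is absent if there is no such $\tau'$. Suppose that this component vanishes. If $\tau'$ does not exist, or if $\tau'=\tau$, then $\mathsf H^\tau=0$, since $p$ is odd. Otherwise $(\mathsf H^\tau,\mathsf H^{\tau'})$ is a multiple of $(\mathsf G^{\tau'},-\mathsf G^\tau)$. The space thus has dimension at most $e/2$, and it contains at most $p^{\lfloor e/2\rfloor}$ elements of $\Obar_P$.

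Now let $h\in\Obar_P$ have $\Sigma\neq0$. Taking $p$th powers permutes the embeddings and shifts the indices, so $\Sigma(l+1,l'+1)=\Sigma(l,l')^p$. Each row of $\Sigma$ is therefore obtained from the previous one by a fixed semilinear bijection. Since $\Sigma$ has rank at most $2e$, any $2e$ consecutive rows span all the rows. The same holds for columns. Hence $\Sigma$ has a non-zero entry with $0\leq l<2e$ and $k+2e\leq l'<k+4e$. Take $j=l'-l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rank}]
Let $h$ and $j$ be as in Lemma \ref{l:sigma}. Put $L=2k+4e$ and $n_0=\lfloor D/L\rfloor$. For $1\leq n\leq n_0$, let $l_n=(n-1)L+k-1$, and define intervals of integers
\[
I_{1,n}=\{l_n+j\},\qquad I_{i,n}=[l_n-i+2,\ l_n+i-2]\quad(2\leq i\leq k).
\]
By the \emph{ends} of an interval $[l^-+1,l^+]$ we mean $l^-$ and $l^+$. The ends of the $I_{i,n}$ are all distinct, and they lie in $[0,D)$. Let $\one_l$ be the periodic indicator sequence of $l$. To the interval $I_{i,n}$ with ends $l^\pm$ we attach the vectors
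\[
b_{2i-1,n}=\one_{l^-}+\one_{l^+},\qquad b_{2i,n}=-2A\,(\one_{l^-}-\one_{l^+}).
\]

We evaluate $T_h$ at $(b_{1,n_1},\dots,b_{m,n_m})$. At most two of these vectors are non-zero at any index, so $u=u'=1-\beta_2/(2A)$. If $n_{2i-1}\neq n_{2i}$ for some $i$, then $\eps_{2i}$ does not occur in $u$, and the value is zero. Otherwise write $I_i=I_{i,n_{2i}}$. For $0\leq l<D$ we have $u_l=J_{l+1}/J_l$, where
\[
J_l=\prod_{i=1}^k\bigl(1+\eps_{2i-1}\eps_{2i}\one_{I_i}(l)\bigr),\qquad J_0=J_D=1.
\]
Put $Y_l^\tau=y_l^\tau/(\Gamma_l^\tau J_l)$. Equation \eqref{eq:symbol} becomes $Y_{l+1}^\tau=Y_l^\tau+\mathsf G_l^\tau/J_l$, with $Y_D^\tau=Y_0^\tau/N_\tau$. Its solution is
\[
Y_l^\tau=\sum_{0\leq l'<D}(\kappa_\tau+\one_{l'<l})\,\mathsf G_{l'}^\tau/J_{l'},\qquad\kappa_\tau=\frac{N_\tau}{1-N_\tau}.
\]
The value of $T_h$ is therefore
\[
\sum_\tau\sum_{0\leq l,l'<D}\mathsf H_l^\tau\mathsf G_{l'}^\tau(\kappa_\tau+\one_{l'<l})\prod_{i=1}^k\bigl(\one_{I_i}(l)-\one_{I_i}(l')\bigr).
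\]

Write $n'=n_2$ and $n=n_4$. The product vanishes unless $\{l,l'\}=\{l_n,l_{n'}+j\}$ and $n_{2i}=n$ for all $i\geq2$. In that case it equals $-1$ if $l=l_n$, and $(-1)^{k-1}=1$ if $l'=l_n$. The value is then
\[
\mathsf M(n,n')=\one_{n\leq n'}\,\Sigma(l_n,l_{n'}+j)+\sum_\tau\bigl(\kappa_\tau\mathsf G_{l_n}^\tau\mathsf H_{l_{n'}+j}^\tau-(\kappa_\tau+1)\mathsf H_{l_n}^\tau\mathsf G_{l_{n'}+j}^\tau\bigr).
\]
The first term is a triangular matrix with non-zero diagonal, and the sum has rank at most $2e$. So $\mathsf M$ has rank at least $n_0-2e$.

We have shown that $T_h$ restricts to the form
\[
\sum_{n,n'}\mathsf M(n,n')\,X_{1,n'}X_{2,n'}\,X_{3,n}\cdots X_{m,n}.
\]
Its variety is a union of pieces indexed by the sets $\mathcal N$ of columns. On such a piece, $X_{2,n'}=0$ for $n'\in\mathcal N$, and $\sum_n\mathsf M(n,n')X_{3,n}\cdots X_{m,n}=0$ for $n'\notin\mathcal N$. All fibers of the map $X\mapsto(X_{3,n}\cdots X_{m,n})_n$ have the same dimension. Hence the piece has codimension at least $|\mathcal N|+(\operatorname{rank}\mathsf M-|\mathcal N|)$, and $\GR(T_h)\geq\operatorname{rank}\mathsf M$.
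\end{proof}

\section{The Global Matrix}\label{s:global}

We keep the notation of \S\ref{s:double}. Suppose that $\alpha$ is a root for $f_b$. By Propositions \ref{p:eigen} and \ref{p:solve}, there is an eigenvector of the form $\omega+R_b\omega+\pi S_b\omega$ with $0\neq\omega\in H$. Its polar parts at the places of $S_0$ show that $\omega$ is killed by the operator
\[
\Theta_b:H\to H,\qquad\Theta_b\omega=\Bigl(N_Q\bigl(C_b(\omega+R_b\omega+\pi S_b\omega)\bigr)\Bigr)_{Q\in S_0}-\diag(\pi^{\lambda-n_i})\,\omega.
\]

\subsection{Local Normal Forms}

Let $N_Q^0$ be obtained from $N_Q$ by keeping only the entries $N_{ij}$ for which $i$ is not high and \eqref{eq:support} holds. Let $C_{b,Q}$ be the endomorphism of $H_Q$ that multiplies by $C_b$ and takes the polar part. It is triangular, and congruent to $1$ modulo $\pi$. Let $\Pi_Q$ be the projection onto the middle and high coordinates, and put
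\[
\Theta^0=\bigoplus_{Q\in S_0}\bigl(N_Q^0C_{b,Q}-\Pi_Q\bigr),\qquad\Lambda\omega=\bigl(\pi^{-1}N_Q(C_bS_b\omega)\bigr)_{Q\in S_0}.
\]
By Lemma \ref{l:entries}, $N_Q-N_Q^0$ is divisible by $\pi$, and so is the restriction of $N_Q$ to regular forms. Therefore
\begin{equation}\label{eq:theta}
\Theta=\Theta^0+\pi\Theta^1+\pi^2\Lambda,\qquad\Theta^0,\Theta^1\text{ slow},\quad v_{1/2}(\Lambda)\geq0.
\end{equation}
The reductions of $\Theta^0$ and $\Theta^1$ are obtained by setting $C_b=1$ and $R_b=0$. They depend only on $f_0$, and not on $P$, $A$ or $b$.

\begin{definition}
A place $Q\in S_0$ is \emph{small} if it is finite and $d_Q<p$. We put
\[
r_0(f_0)=\#\{Q\text{ small}\}+\sum_{Q\in S_0\text{ not small}}d_Q[k_Q:\F_p].
\]
\end{definition}

At a small place, $i$ is low, middle or high according as $i<d/2$, $i=d/2$ or $i>d/2$. Moreover $w_i=d/2$ exactly when $i=d/2$. We call a low index at a small place \emph{deficient} if $w_i>d/2$.

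\begin{lemma}\label{l:normal}
There are slow, integrally invertible maps $V,V'$, whose reductions depend only on $f_0$, such that $V\Theta^0V'$ has block form $\diag(1,0,*)$. The second block is finite and square, and its rows are the deficient rows. The third block has size at most $r_0(f_0)$ over $\calO$.
\end{lemma}
\begin{proof}
We use row and column operations, all of which are slow by Lemma \ref{l:calculus}. On the high rows, $\Theta^0$ is minus the projection to the high coordinates. We first use these rows to clear the high columns from all other rows. At a place that is not small, we put all low and middle coordinates in the third block.

Let $Q$ be small. A row $i$ that is not high is supported on the columns $j\geq w_i$. The deficient rows are therefore now zero, and the middle row involves only the middle column. By Lemma \ref{l:entries}(4), each remaining low row has an invertible entry in the low column $w_i$. These rows and columns form an invertible triangular matrix. Column operations turn it into the identity and clear the rest of these rows.

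The middle entry, if there is one, reduces to a map $y\mapsto\sigma^{-1}(\gamma'y)-y$ on $\Obar_Q$. After extending scalars to $\Fbar$, its kernel consists of solutions of a first-order recurrence, so it has dimension at most $1$. We may thus split this entry into an identity block and a block of size at most $1$.
\end{proof}

Let $B$ be the second diagonal block of the reduction of $V\Theta^1V'$. We put
\[
r_1(f_0)=\dim_\F\ker B,\qquad r(f_0)=r_0(f_0)+r_1(f_0).
\]

\subsection{The Deficient Block}

The size of $B$ can be proportional to the conductor degree. We now show that its kernel is usually small. The leading term argument is of the kind used for generic Newton polygons in \cite{Zhu2,BlF}. The averaging is an instance of the method of multiplicities \cite{DKSS}.

\begin{proposition}\label{p:corank}
The number $r_1(f_0)$ depends only on the polar parts of $f_0$ at its small poles of order at least $3$. Fix these poles and their orders, and choose the polar parts uniformly at random. Then the mean of $r_1$ is at most $2p^3$ times the number of these poles.
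\end{proposition}
\begin{proof}
By the proof of Lemma \ref{l:normal}, $\ker B$ is isomorphic to the space of $\omega\in H/\frakm H$, supported on the low indices at small places, such that
\begin{align*}
(\overline\Theta{}^0\omega)_i&=0&&\text{if $i$ is low and not deficient},\\
(\overline\Theta{}^1\omega)_i+\sum_{j'\text{ high}}\sigma^{-1}\bigl(\overline N_{ij'}(\overline\Theta{}^1\omega)_{j'}\bigr)&=0&&\text{if $i$ is deficient}.
\end{align*}
The equation for $i=0$ says that $\omega_0=0$, and we discard this index. Only poles with $d\geq3$ remain, so we may assume that $p\geq5$.

Put $(h_i',w_i')=(h_i+1,w_i-d)$ if $i$ is deficient, and $(h_i',w_i')=(h_i,w_i)$ otherwise. Apply $\sigma$ to the $i$th equation, and use Lemma \ref{l:entries}. The result has the main term
\[
\overline c\sum_{1\leq j<d/2}G_{h_i'}(j-w_i')\,\omega_j.
\]
For deficient $i$ there are three further kinds of terms.
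\begin{enumerate}
\item[(a)] The terms $\overline c\,G_{h_i'}(-w_i'-n)\,\omega_{-n}$ with $n\geq1$. Here $\omega_{-n}$ is a regular coefficient of the global form $\omega$ at $Q$. It is a linear function of the unknowns that depends only on the positions of the poles.
\item[(b)] The term $-\sigma(\omega_i)$, if $h_i'=\lambda$.
\item[(c)] The terms $\overline c\,G_{h_i}(j'-w_i)\,\sigma^{-1}\bigl(\overline c\,G_{\lambda+1}(j-w_{j'})\,\omega_j\bigr)$, where $j$ is low, $j'<d$ and $h_{j'}=\lambda+1$.
\end{enumerate}
The other high rows do not contribute, by Lemma \ref{l:entries}(2) and the inequality $\lambda\geq2$. Write $t^df_0=A_0+A_1t+\cdots$ at $Q$. Every $G_h(\delta)$ above has $\delta<d$, so it is a polynomial in the polar coefficients $A_0,\dots,A_{d-1}$. This proves the first claim.

Extend scalars from $\F$ to $\Fbar$. The system becomes a square matrix $\mathcal B$, with rows and columns indexed by triples $(Q,l,i)$, where $0\leq l<[k_Q:\F_p]$. At the index $l$, the coefficient $A_\delta$ acts by $A_\delta^{p^l}$, and $\sigma$ shifts $l$ cyclically. We regard the polar coefficients at all the poles as independent variables, and claim that $\det\mathcal B\neq0$.

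Give $A_\delta$ weight $\delta$, so that $G_h(\delta)$ is homogeneous of weight $\delta$. In row $(Q,l,i)$ and column $(Q',l',j)$, the main term has weight $p^{l'}j-p^lw_i'$, and occurs only if $(Q,l)=(Q',l')$. The terms (a), (b) and (c) have strictly smaller weight. For (b) this holds because $w_i'<0$, and for (c) because $j'-w_i<-w_i'$. It is therefore enough to show that each local determinant
\[
\det\bigl(G_{h_i'}(j-w_i')\bigr)_{1\leq i,j\leq J},\qquad J=\lceil d/2\rceil-1,
\]
is non-zero. The $w_i'$ are distinct integers not exceeding $J$, and $1\leq h_i'<p$. If some $w_i'$ equals $J$, then row $i$ has exactly one non-zero entry, which lies in column $J$. Otherwise choose $i$ with $w_i'$ minimal. The variable $A_{J-w_i'}$ then occurs only in the entry $(i,J)$, and it occurs linearly with non-zero coefficient. In both cases it suffices to treat the minor without row $i$ and column $J$. The remaining $w'$ do not exceed $J-1$, so the claim follows by induction.

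Finally, specialize the variables one at a time to random elements of $k_Q$, or of $k_Q^\times$ in the case of $A_0$. A variable at $Q$ occurs only in the rows at $Q$. Summing the degrees of these rows shows that every minor has degree at most $p^2|k_Q|$ in it. At each step, choose a non-zero minor of maximal size. If the rank drops by $\delta$ at some value of the variable, then this minor vanishes there to order at least $\delta$. The mean drop in rank is thus at most $2p^2$. There are fewer than $p$ variables at each pole, which proves the proposition.
\end{proof}

\subsection{Elimination}

\begin{proposition}\label{p:matrix}
Let $f_0$ have conductor degree at most $n$. There are an integer $r\leq r(f_0)$ and a set $\mathcal P(f_0)$ of at most $2(n+2)|\F|^r$ places with the following property. Let $(P,A)$ be admissible, with $P\notin S_0\cup\mathcal P(f_0)$. Then there is a function $M:W_P\to\Mat_r(\calO)$ of the form \eqref{eq:shape} such that:
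\begin{enumerate}
\item If $\alpha$ is a root for $f_b$, then $\det M(b)=0$.
\item For every odd $k\geq3$, the hypothesis of Proposition \ref{p:halving} holds with $g=\lfloor D/(2k+4e)\rfloor-2e$.
\end{enumerate}
\end{proposition}
\begin{proof}
After constant changes of bases in the second block, we may assume that $B=\diag(1,0)$. The \emph{pivot} coordinates are those of the first block and of the invertible part of $B$. The other coordinates span a free module of rank $r\leq r(f_0)$. Let $\iota$ and $\pr$ be the corresponding inclusion and projection.

Put $\Xi=V(\Theta^0+\pi\Theta^1)V'$. Its pivot block is $\diag(1,\pi)$ times a slow operator whose reduction is block lower triangular with identity diagonal. The blocks of $\Xi$ joining pivot and non-pivot coordinates are $\pi$ times slow operators. Let $\mathcal G$ be the inverse of the pivot block, extended by zero. Then $\pi\mathcal G$ is slow, and so are
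\[
X=V'(1-\mathcal G\Xi)\iota,\qquad Y=\pr(1-\Xi\mathcal G)V,\qquad M'=\pr(\Xi-\Xi\mathcal G\Xi)\iota.
\]
Their reductions depend only on $f_0$. Put $\mathcal G'=V'\mathcal GV$, and define
\[
M''=Y\Lambda(1+\pi^2\mathcal G'\Lambda)^{-1}X,\qquad M=M'+\pi^2M''.
\]
We have $v_{1/2}(\pi^2\mathcal G'\Lambda)\geq1$. Hence $v_{1/2}(M'')\geq0$, and $M''$ has symbol $\overline Y\Lambda^\sharp\overline X$.

Suppose that $\Theta_b\omega=0$ with $\omega\neq0$, and put $\bv=\pr V'^{-1}\omega$. Applying $\mathcal G'$ to the equation gives $(1+\pi^2\mathcal G'\Lambda)\omega=X\bv$, so $\bv\neq0$. Applying $Y$ then gives $M(b)\bv=0$. This proves (1).

It remains to compute the symbol. Let $\bv\in\F^r$ be non-zero. The reduction of $(1-\mathcal G\Xi)\iota$ has no component in the first block, and $V'$ only mixes low and middle coordinates. Hence $\overline X\bv$ is non-zero and is supported on indices that are not high. There $\nu(j)=0$, so $\overline X\bv$ defines a non-zero rational form $\omega_\bv$ with coefficients in $\F\otimes\F_q$. Its poles lie in $S_0$ and have order at most $d_Q$.

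Let $\bw\in\F^r$ be non-zero. The reduction of $\pr(1-\Xi\mathcal G)$ vanishes on the first block. By the construction of $V$, the functional $\bw^t\overline Y$ therefore has the form
\[
\sum z_i\be_i\mapsto\sum_{Q\in S_0}\ \sum_{i\text{ not high}}\Tr_{\Obar_Q/\F}\Bigl(a_{Q,i}\Bigl(z_i+\sum_{j\text{ high}}\sigma^{-1}(\overline N_{ij}z_j)\Bigr)\Bigr),
\]
where the $a_{Q,i}\in\Obar_Q$ are not all zero. By \eqref{eq:support}, the high indices $j$ that occur here are not divisible by $d$. Let $\Psi_\bw\in\F\otimes\F_q(x)$ have poles only in $S_0$, and the same principal part at each $Q\in S_0$ as
\[
\sum_{i\text{ not high}}\frac{\overline c\,\sigma(a_{Q,i})}{(h_i+1)!}\,t^{pi}f_0^{h_i+1}.
\]
The function $t^{pi}f_0^{h_i+1}$ has a pole of order $d-w_i=(h_i+1)d-pi$. These orders are distinct and prime to $p$. Hence the derivative $\Psi_\bw'$ is non-zero. It depends linearly on $\bw$.

Let $y$ solve \eqref{eq:symbol} with $g=2A\,\omega_\bv(P)$, and let $\eta$ be the global form with polar part $yt^{-2}dt$ at $P$. This form is holomorphic at every place of $S_0$, including $\infty$. Proposition \ref{p:solve}(3), Lemma \ref{l:entries}(3) and the residue theorem give
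\begin{equation}\label{eq:pairing}
\bw^t\overline Y\Lambda^\sharp\overline X\bv=\sum_{Q\in S_0}\Tr_{\Obar_Q/\F}\Res_Q(\Psi_\bw\eta)=-\Tr_{\Obar_P/\F}\bigl(\Psi_\bw'(P)\,y\bigr).
\end{equation}

Let $\mathcal P(f_0)$ be the set of places outside $S_0$ at which some $\omega_\bv$ or $\Psi_\bw'$ vanishes, with $\bv,\bw\neq0$. Each of these has a polar divisor of degree at most $n+2$, so it vanishes at no more than $n+2$ places. For $P\notin\mathcal P(f_0)$, we have $\omega_\bv(P)\neq0$ for all $\bv\neq0$, and the map $\bw\mapsto h=-\Psi_\bw'(P)$ is injective. By \eqref{eq:pairing}, $T_{\bw,\bv}$ is the form $T_h$. Thus (2) follows from Proposition \ref{p:rank}.
\end{proof}

\begin{theorem}\label{t:fiber}
Let $f_0$ have conductor degree at most $n$, and suppose that $r(f_0)\leq n^{1/20}$. Let $(P,A)$ be admissible, with $\deg P\geq\sqrt n$ and $P\notin S_0\cup\mathcal P(f_0)$. Then $\alpha$ is a root for $f_b$ for a proportion $O(n^{-1/60})$ of the $b\in k_P$.
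\end{theorem}
\begin{proof}
We may assume that $n$ is large. Take $M$ from Proposition \ref{p:matrix}. The proportion in question is at most $\Prob(Z_k)$ for every $k$. Apply Proposition \ref{p:halving} for each odd $k$ with $3\leq k\leq(\log n)/20$. Since $(\log42)/10<3/8$, we have $42^{-2k}g\gg n^{1/8}$. On the other hand, $kr^2\leq n^{1/10}\log n$. The error terms therefore sum to $O(\exp(-n^{1/9}))$. There are $(\log n)/40+O(1)$ values of $k$, so the main term is $O(n^{-(\log2)/40})$. Finally, $(\log2)/40>1/60$.
\end{proof}

\section{Families of Artin--Schreier Characters}

We finish by showing that almost all of $\calF_n$ is a disjoint union of the families treated in Theorem \ref{t:fiber}.

\subsection{The Poles of a Typical Character}

Give a polar part of conductor degree $j$ the \emph{mass} $q^{-j}$, and write $|Q|=|k_Q|$. For $p\nmid d$, the polar parts of order $d$ at $Q$ have total mass
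\begin{equation}\label{eq:mass}
m_{Q,d}=(1-|Q|^{-1})\,|Q|^{-1-\lfloor d/p\rfloor}.
\end{equation}
The following count is known \cite{Lagemann}.

\begin{lemma}\label{l:count}
We have $\#\calF_n\sim C_1q^nn^{p-2}$ for some $C_1>0$.
\end{lemma}
\begin{proof}
We have
\[
\sum_n\#\calF_n\,q^{-n}X^n=p\prod_Q\Bigl(1+\sum_dm_{Q,d}X^{(d+1)\deg Q}\Bigr).
\]
Compare this with the Euler product of $\prod_{j=2}^p(1-X^j)^{-1}$. The quotient converges on a disk of radius greater than $1$, and it is positive at $X=1$. The series thus has a pole of order $p-1$ at $X=1$. Its other poles on the unit circle have smaller order, because $1-X^2$ and $1-X^3$ have no other common root.
\end{proof}

Call $P$ a \emph{usable pole} of $f\in\calF_n$ if $\deg P\geq\sqrt n$ and the polar part of $f$ at $P$ is $At^{-2}+bt^{-1}$ with $(P,A)$ admissible. Let $f^{(P)}$ be obtained from $f$ by removing this polar part. By Proposition \ref{p:corank}, we have $r(f^{(P)})\leq r(f)$. Let $N$ be the order of $\rho$, and put $c_1=\varphi(N)/(4N)$.

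\begin{lemma}\label{l:typical}
Choose $f\in\calF_n$ uniformly at random.
\begin{enumerate}
\item The probability that $r(f)>n^{1/20}$ is $O(n^{-1/20}\log n)$.
\item The probability that $f$ has no usable pole is $O(n^{-c_1})$.
\item The probability that $r(f)\leq n^{1/20}$ and some usable pole $P$ lies in $\mathcal P(f^{(P)})$ is $O(n^{-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{l:count}, the probability of a pole of order $d$ at $Q$ is $O(m_{Q,d})$. Summing \eqref{eq:mass} over $\deg Q\leq n$ shows that $r_0(f)$ has mean $O(\log n)$. Given the poles and their orders, the polar parts are independent and uniform. By Proposition \ref{p:corank}, $r_1(f)$ also has mean $O(\log n)$. Markov's inequality gives (1).

For (2) we use a standard upper bound for multiplicative functions, as in \cite{HT}. Let $g_j$ be $q^{-j}$ times the number of elements of $\calF_j$ with no admissible double pole of degree at least $\sqrt n$. There are at most $2q^\delta/\delta$ places of degree $\delta$. By \eqref{eq:mass}, the polar parts of conductor degree $j$, at all places together, thus have mass $O(1/j)$. Write $n$ as the sum of the conductor degrees of the polar parts of $f$, and remove one polar part at a time. This gives
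\[
ng_n\ll\sum_{j\leq n}g_j\leq p\prod_{\deg Q\leq n}(1+m_Q),
\]
where $m_Q$ is the mass of the permitted polar parts at $Q$. We always have $m_Q\leq(p-1)|Q|^{-1}+O(|Q|^{-2})$. If $\deg Q\geq\sqrt n$ is prime to $N$, then at least half of the double poles are excluded, and $p-1$ may be replaced by $p-\frac32$. The sum of $|Q|^{-1}$ over these places is $\frac{\varphi(N)}{2N}\log n+O(1)$. Hence $g_n\ll n^{p-2-c_1}$, and (2) follows from Lemma \ref{l:count}.

For (3), let $\delta=\deg P$. There are $O(q^{n-3\delta}n^{p-2})$ choices for $f^{(P)}$. For each of them there are $O(n|\F|^{n^{1/20}})$ choices for $P$, and at most $q^{2\delta}$ choices for the polar part at $P$. Summing over $\delta\geq\sqrt n$ bounds the probability by $O(n|\F|^{n^{1/20}}q^{-\sqrt n})$.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{t:central} and \ref{t:general}]
Fix an ordering of the places. For each $f\in\calF_n$ that has a usable pole, let $P$ be the first one. Changing the coefficient $b$ at $P$ changes neither the conductor degree nor the set of usable poles. These $f$ are therefore partitioned into families $\{f_b:b\in k_P\}$ with $f_0=f^{(P)}$.

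By Lemma \ref{l:typical}, all but a proportion $O(n^{-c_1}+n^{-1/20}\log n)$ of $\calF_n$ lies in families that satisfy the hypotheses of Theorem \ref{t:fiber}. Hence $\alpha$ is a root for a proportion $O(n^{-c_0})$ of the $f\in\calF_n$, where $c_0=\min(c_1,\frac1{60})$. This is Theorem \ref{t:general}. If $\alpha=\sqrt q$, then $\rho^4=1$ and $c_1\geq\frac18$, which gives Theorem \ref{t:central}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ss}]
The numerator of the zeta function of $C_f$ is $\prod_{j\in\F_p^\times}L(s,\chi_{jf})$. If there is a non-zero map $\mathrm{Jac}(C_f)\to\mathcal A$, then some Frobenius eigenvalue of $\mathcal A$ is a root for some $jf$. Each of these finitely many eigenvalues is $\sqrt q$ times a root of unity, and $f\mapsto jf$ permutes $\calF_n$. The first claim thus follows from Theorem \ref{t:general}. The second follows because $\mathcal A(\F_q(C_f))/\mathcal A(\F_q)$ embeds in $\Hom_{\F_q}(\mathrm{Jac}(C_f),\mathcal A)$.
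\end{proof}

\end{document}
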